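\documentclass[12pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\F{{\mathbb{F}}}
\def\E{{\mathbb{E}}}
\def\B{{\{0,1\}}}
\def\poly{{\mathrm{poly}}}
\def\wt{{\mathrm{wt}}}
\def\supp{{\mathrm{supp}}}

\begin{document}

\title{Short capacity achieving WOM codes\\ for any number of writes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct binary Write-Once-Memory (WOM) codes that approach capacity at a short block length, for any number $t$ of writes. Encoding and decoding are deterministic, run in polynomial time and never fail.

Our main result is an explicit $t$-write code of rate $\log(t+1)-\epsilon$ and length $\poly(t)\cdot\epsilon^{-1}\log^2(1/\epsilon)$. For $t\geq3$, earlier codes with these guarantees had length exponential in $1/\epsilon$. For fixed $t$ our length is within a factor $O(\log(1/\epsilon))$ of optimal. If the code may be chosen using randomness, then we remove this factor too.

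We also show that every point of the $t$-write capacity region can be approached by explicit codes of length $\poly(t/\epsilon)$.

One of our tools is an explicit family of $\poly(n)$ binary $k\times n$ matrices such that every $k$-dimensional subspace is mapped injectively by one of them. This family also gives a deterministic scheme for memory with defects.
\end{abstract}

\section{Introduction}

A write-once-memory, as defined by Rivest and Shamir \cite{RS82}, is an array of binary cells whose values may change from $0$ to $1$ but never back. Their discovery was that coding makes such a memory reusable: over several rounds it can hold more bits than it has cells, provided that only the latest message has to be readable. The same constraint governs flash memory between two erasures. In the definition below, $y\leq y'$ means that the inequality holds in each coordinate.

\begin{definition}
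A $t$-write WOM code of length $N$ with message sets $\Omega_1,\ldots,\Omega_t$ consists of encoders $E_i$ and decoders $D_i$ with the following property. For all messages $x_i\in\Omega_i$, the words $y_0=0^N$ and $y_i=E_i(y_{i-1},x_i)\in\B^N$ satisfy $y_{i-1}\leq y_i$ and $D_i(y_i)=x_i$. The code stores $\log|\Omega_i|$ bits in round $i$, and its rate is $\sum_i\log|\Omega_i|/N$.
\end{definition}

We call a family of codes \emph{explicit} if one deterministic algorithm computes all its encoders and decoders in polynomial time.

The achievable rates were determined in \cite{RS82,Hee85,FV99}. If round $i$ writes on a fraction $p_i\leq 1/2$ of the cells that are still zero, then asymptotically it can store
\begin{equation}\label{eq:region}
R_i=H(p_i)\prod_{j<i}(1-p_j)
\end{equation}
bits per cell, where $H$ is the binary entropy function. These tuples, and those that they dominate, form the \emph{capacity region}. The largest value of $\sum_iR_i$, called the \emph{capacity}, is $\log(t+1)$. It is attained at
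\begin{equation}\label{eq:opt}
(p_1,\ldots,p_t)=\left(\tfrac1{t+1},\tfrac1t,\ldots,\tfrac12\right).
\end{equation}
We ask how long an explicit code must be in order to come within $\epsilon$ of these rates.

Shpilka \cite{Shp13} constructed explicit two-write codes of rate $H(p)+1-p-\epsilon$ and length $(1/\epsilon)^{O(1/p\epsilon)}$. Shorter two-write codes with randomized encoders appear in the journal version of that paper and in the work of Gabizon and Shaltiel \cite{GS12}. The case $t=2$ was then essentially settled by Chee, Kiah, Vardy and Yaakobi \cite{CKVY20}, whose deterministic second round loses only about one bit. They also gave short three-write codes of rate approaching $1.809$, while the capacity for three writes is $2$.

For $t\geq3$ much less was known. The explicit capacity achieving codes of Shpilka \cite{Shp14} have length $(t/\epsilon)^{O(t/\epsilon)}$, and he asked whether length $\poly(1/\epsilon)$ is possible. The polar WOM codes of Burshtein and Strugatski \cite{BS13} achieve capacity efficiently, but they use shared randomness and a write may fail. As far as we know, Shpilka's question has remained open for every $t\geq3$.

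\subsection{Our results}

Our main theorem extends the two-write theorem of \cite{Shp13} to any number of writes, with a length that is nearly linear in $1/\epsilon$.

\begin{theorem}\label{thm:main}
Let $t,q\geq2$, let $p_1\in[0,1]$ be rational and let $p_2,\ldots,p_t\in\{\frac12,\frac13,\ldots,\frac1q\}$. For every $n\geq q$ there is an explicit $t$-write WOM code of length $n+O(tq\log q\cdot\log^2n)$ that stores at least $R_in$ bits in round $i$, where $R_i$ is given by \eqref{eq:region}.

In particular, for every $n>t$ there is an explicit $t$-write WOM code of length $$n+O(t^2\log t\cdot\log^2n)$$ that stores at least $n\log(t+1)$ bits in total.
\end{theorem}

Thus, rate $\log(t+1)-\epsilon$ is reached at length $O(t^2\log^2t\cdot\epsilon^{-1}\log^2(t/\epsilon))$. For $t=2$ the codes of \cite{CKVY20} are slightly shorter, so the new cases are $t\geq3$. As in \cite{Shp13}, placing copies of a code side by side gives, for fixed $t$ and $\epsilon$, arbitrarily long codes that are encoded and decoded in linear time and logarithmic space.

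The next theorem shows that the right number of extra cells is $\Theta(\log n)$, and that this can be attained with efficient encoding and decoding.

\begin{theorem}\label{thm:optimal}
Fix $t\geq2$. Every $t$-write WOM code that stores $n\log(t+1)$ bits has length at least $n+\Omega(\log n)$. Conversely, there is a randomized polynomial time algorithm that, with probability at least $1-1/n$, outputs the description of such a code of length $n+O(\log n)$. Given the description, encoding and decoding are deterministic, take polynomial time and are correct for all messages.
\end{theorem}

Theorem~\ref{thm:main} needs $1/p_i$ to be an integer for $i\geq2$. A different construction covers all other rates, including the case where all rounds store the same amount.

\begin{theorem}\label{thm:region}
There is a constant $\gamma>0$ such that for all $t$ and $n$, and all rational $p_1,\ldots,p_t\in[0,\frac12]$, there is an explicit $t$-write WOM code of length $n+O(t^2n^{1-\gamma})$ that stores at least $R_in$ bits in round $i$.
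\end{theorem}

Hence length $\poly(t/\epsilon)$ suffices throughout the capacity region, which answers the question of \cite{Shp14}.

The proof of Theorem~\ref{thm:main} uses the following objects, called \emph{lossless rank dispersers} in \cite{GRSZ26}.

\begin{theorem}\label{thm:disperser}
Let $r$ be a prime, $n\geq2$ and $1\leq k\leq n$. There is a family of $k\times n$ matrices $A_s$ over $\F_r$, indexed by strings $s$ of $O(\log r\cdot\log n)$ bits, such that for every $k$-dimensional subspace $V\subseteq\F_r^n$ some $A_s$ is injective on $V$. One can compute $A_s$ from $s$, and a suitable $s$ from a basis of $V$, in deterministic time $\poly(n,r)$.
\end{theorem}

Over $\F_2$ this family has polynomial size. Shpilka \cite{Shp13} asked for such a family in the special case of coordinate subspaces, even with only $k-\epsilon n$ rows. Families of polynomial size were known over large fields \cite{GR08,GRSZ26}, while the binary construction of \cite{GRSZ26} has size $O(\log k)^k\cdot kn$.

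\subsection{Organization}

Section~\ref{sec:earlier} recalls the two-write constructions and explains why they do not extend to more rounds. Section~\ref{sec:method} outlines our idea. Theorem~\ref{thm:main} is proved in Section~\ref{sec:construction}, using Theorem~\ref{thm:disperser}, which we prove in Section~\ref{sec:dispersers} and apply to defective memory in Section~\ref{sec:defects}. Sections~\ref{sec:optimal} and~\ref{sec:region} contain the proofs of Theorems~\ref{thm:optimal} and~\ref{thm:region}.

\subsection{Notation}

Logarithms are to base $2$. A cell is \emph{free} if it holds $0$. The set of nonzero coordinates of a vector $v$ is $\supp(v)$, and its size is $\wt(v)$. For an integer $q=r_1\cdots r_\omega$, written as a product of not necessarily distinct primes, we let $G_q=\F_{r_1}\times\cdots\times\F_{r_\omega}$. A vector $v\in G_q^n$ has \emph{components} $v^{(j)}\in\F_{r_j}^n$. We will often use the identity
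\begin{equation}\label{eq:H}
H(1/q)=\log q-(1-1/q)\log(q-1).
\end{equation}

\section{The constructions of \cite{CGM86,Shp13,CKVY20}}\label{sec:earlier}

Suppose that the set $T$ of free cells has size $k$. A write amounts to choosing the set $T'\subseteq T$ of cells that stay free, that is, a binary vector $v$ supported on $T$. In the coset coding of Cohen, Godlewski and Merkx \cite{CGM86} the message is $Av$ for a fixed matrix $A$, and encoding means solving a linear system. In \cite{Shp13} the encoder picks $A$ from the Wozencraft ensemble, according to $T$, and stores its index. The index is long, so it is shared among exponentially many blocks. Chee et al.\ \cite{CKVY20} need no index. They assign to the messages subspaces of dimension $n-k+1$ that pairwise meet only in zero. Each of these contains a nonzero vector supported on $T$.

All three methods store about $k$ bits and typically use up half of $T$. This is right for the last round. By \eqref{eq:opt}, however, an earlier round should use only a fraction $1/q$ of $T$, for some $q\geq3$, and store $kH(1/q)$ bits. This seems to call for an unbalanced solution of a binary linear system. In \cite{Shp14} such a solution is found by exhaustive search, which forces the exponential length.

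\section{Our method}\label{sec:method}

We solve the linear system over an alphabet of size $q$, and write only the \emph{support} of the solution. A system of $k$ equations in unknowns indexed by $T$ absorbs $k\log q$ bits of the message. Its solution $v\in G_q^T$ typically vanishes on a fraction $1/q$ of $T$, which is exactly the fraction that we may use.

The reader sees $\supp(v)$ but not the nonzero values of $v$. These amount to $(1-1/q)k\log(q-1)$ bits, and we add them to the part of the message that is still waiting to be written. By \eqref{eq:H}, the net progress is $kH(1/q)$ bits, so nothing is lost. We therefore process $T$ in pieces of geometrically decreasing size, letting later pieces carry the values of earlier ones, and the reader decodes backwards. Obtaining a biased bit from a larger alphabet is an idea of Gallager \cite{Gal68}, and the accounting is a form of bits-back coding \cite{HvC93,TBB19}.

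Two things are needed to make this work in the worst case. First, each system must be nonsingular, and Theorem~\ref{thm:disperser} provides this at a cost of $O(\log n)$ bits for fixed $q$. Second, the weight of $v$ must be controlled. Even the usual deviation of $\sqrt k$ is more than we can afford, so we shift the right hand side of each system in a way that partly cancels the deviation of the earlier pieces. This also costs $O(\log n)$ bits. As there are $O(\log n)$ pieces, a round needs a \emph{header} of $O(\log^2n)$ bits, which we write on cells reserved for that round.

\section{Capacity achieving $t$-write WOM codes}\label{sec:construction}

Throughout this section $2\leq q\leq n$, $\theta=1/q$, $\nu=\theta(1-\theta)$ and $G=G_q$. We assume that $n$ exceeds a suitable absolute constant, since otherwise every message fits in the header.

\subsection{Controlling the weight}

\begin{lemma}\label{lem:steer}
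Let $S\subseteq[n]$ have size $k\geq2q$, and let $B,D$ be rationals with $6\nu k\leq B\leq n$ and $D^2\leq B$. Given $m\in G^k$, one can find in polynomial time a vector $v\in G^n$ supported on $S$, and a string $h$ of $O(\log q\cdot\log n)$ bits, such that
\begin{enumerate}
\item $m$ can be computed from $v$, $h$ and $k$ in polynomial time;
\item $\big(D+\wt(v)-(1-\theta)k\big)^2\leq B-\nu k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=\wt(v)-(1-\theta)k$ and $\sigma^2=\nu k\geq1$, and consider
$$P=(D-X)^2\big((D+X)^2-(B-\sigma^2)\big).$$
The second requirement holds whenever $P<0$. If $v$ is uniform among the vectors supported on $S$, then $\E X=0$, $\E X^2=\sigma^2$ and $\E X^4\leq3\sigma^4+\sigma^2\leq4\sigma^4$. Hence
\begin{align*}
\E P&\leq D^4-2D^2\sigma^2+4\sigma^4-(B-\sigma^2)(D^2+\sigma^2)\\
&=D^2(D^2-B-\sigma^2)+\sigma^2(5\sigma^2-B)\leq-1.
\end{align*}
We fix the $\omega\leq\log q$ components of $v$ one at a time, keeping the later ones uniform. Each step will increase the expectation of $P$ by at most $O(n^{-3})$, so at the end $P<0$.

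Consider component $j$ and let $r=r_j$. By Theorem~\ref{thm:disperser} we can find a matrix $A_s$ over $\F_r$ whose columns in $S$ are independent. We shift the message using the small-bias generator of \cite{AGHP92}. Take an extension $K$ of $\F_r$ with $n^{12}\leq|K|\leq n^{13}$, and for $a,b\in K$ let $d(a,b)=(\mathrm{Tr}(ab^i))_{0\leq i<k}\in\F_r^k$. The candidate for $v^{(j)}$ given by $(a,b)$ is the unique vector supported on $S$ that satisfies
\begin{equation}\label{eq:system}
A_sv^{(j)}=m^{(j)}+d(a,b).
\end{equation}

Let $(a,b)$ be uniform. A nonzero linear form in $d(a,b)$ equals $\mathrm{Tr}(af(b))$ for a nonzero polynomial $f$ of degree less than $k$. It is therefore uniform, given $b$, unless $f(b)=0$. Any four coordinates of $v^{(j)}$ in $S$ are affine functions of $d(a,b)$ with independent linear parts. So they are jointly uniform for all but $r^4k$ values of $b$, and their distribution is $n^{-7}$-close to uniform.

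Now, $P$ is a polynomial of degree $4$ in the indicators of the events $v_i\neq0$, and the absolute values of its coefficients sum to $O(n^4)$. Replacing a uniform $v^{(j)}$ by a random candidate thus changes $\E P$ by $O(n^{-3})$. We try all pairs $(a,b)$ and keep one that minimizes the conditional expectation. This expectation is easy to compute, because given the fixed components $\wt(v)$ is a constant plus a binomial variable.

The string $h$ lists $s,a,b$ for every component. Its length is $\sum_jO(\log r_j\cdot\log n)=O(\log q\cdot\log n)$, and $m$ is recovered from \eqref{eq:system}.
\end{proof}

\subsection{The construction}

We describe a single round. Its input is the set $T\subseteq[n]$ of free cells and a message, given as an integer $0\leq x<2^{|T|H(\theta)+1}$. The encoder maintains the number $L$ of unprocessed cells of $T$, an integer $z$ holding the data that is waiting to be written, and the accumulated deviation $D$. Initially $L=|T|$, $z=x$ and $D=0$. The header begins with $|T|$.

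\paragraph{Step I.} While $L\geq6q^2$, do the following.

\subparagraph{Step I.i.} Let $k=\lfloor L/3q\rfloor$ and let $S$ consist of the first $k$ unprocessed cells of $T$. Write $z=q^kz_0+m$ with $0\leq m<q^k$, and view $m$ as an element of $G^k$.

\subparagraph{Step I.ii.} Apply Lemma~\ref{lem:steer} with $B=\nu L$ to obtain $v$ and $h$. Write $1$ on the cells of $S\setminus\supp(v)$, and append $h$ and $\max S$ to the header.

\subparagraph{Step I.iii.} Let $k'=\wt(v)$, and view the list of nonzero entries of $v$ as an integer $0\leq u<(q-1)^{k'}$. Set
$$z\leftarrow(q-1)^{k'}z_0+u,\qquad L\leftarrow L-k,\qquad D\leftarrow D+k'-(1-\theta)k.$$

\paragraph{Step II.} Append $z$ to the header. The $L$ unprocessed cells stay free.

\paragraph{Decoding.} The decoder sees the header and the new set $T'$ of free cells. From $|T|$ it computes the value of $k$ in every iteration, and then it undoes the iterations from last to first. The support of $v$ is the part of $T'$ that lies after the previous value of $\max S$ and not after the current one. This gives $k'$, and dividing $z$ by $(q-1)^{k'}$ gives $z_0$ and $u$. Now $v$ is known, hence so are $m$ and the earlier value $q^kz_0+m$ of $z$. The last value recovered is $x$.

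\subsection{Analysis}

\begin{lemma}\label{lem:invariant}
After $i$ iterations of Step I we have $D^2\leq\nu L$ and $z<2^{LH(\theta)+i+1}(q-1)^D$.
\end{lemma}

\begin{proof}
Both bounds hold for $i=0$. In an iteration we have $k\geq2q$ and $L\geq6k$, so Lemma~\ref{lem:steer} applies, and it preserves the first bound.

Let $Z$ be the bound on $z$ before the iteration. Since $H(\theta)\geq(\log q)/q$ and $|D|\leq\sqrt{L/q}\leq L/2q$, we have $Z\geq q^{L/2q}\geq q^k$. Hence $z_0+1\leq2Zq^{-k}$. By \eqref{eq:H}, the new value of $z$ is less than
$$2Zq^{-k}(q-1)^{k'}=2Z\cdot2^{-kH(\theta)}(q-1)^{k'-(1-\theta)k},$$
which is the required bound.
\end{proof}

\paragraph{Free cells.} At the end of the round
$$|T'|=(1-\theta)(|T|-L)+D+L=(1-\theta)|T|+D+L/q.$$
If no iteration took place then $D=0$. Otherwise $L\geq5q^2$, and so $|D|\leq\sqrt{L/q}\leq L/q$. In both cases $|T'|\geq(1-\theta)|T|$.

\paragraph{Header.} An iteration decreases $L$ by at least $L/6q$, so there are $O(q\log n)$ iterations. Each adds $O(\log q\cdot\log n)$ bits to the header. At the end $L<6q^2$, so by Lemma~\ref{lem:invariant} the final $z$ has $O(q\log n)$ bits. The header therefore has $O(q\log q\cdot\log^2n)$ bits.

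\paragraph{Rate.} The code of Theorem~\ref{thm:main} has $n$ main cells and a separate header area for each round. In the first round we write a set of size $\lfloor p_1n\rfloor$, identified with its lexicographic rank. This stores $H(p_1)n-O(\log n)$ bits, and the missing bits go to the header. In round $i\geq2$ we run the construction with $\theta=p_i$. By induction, that round starts with at least $n\prod_{j<i}(1-p_j)$ free main cells, so it can store any message of $\lceil R_in\rceil$ bits. The headers take $O(tq\log q\cdot\log^2n)$ cells in total. For the choice \eqref{eq:opt}, identity \eqref{eq:H} gives
$$\sum_{i=1}^tR_i=\sum_{j=2}^{t+1}\frac{j\log j-(j-1)\log(j-1)}{t+1}=\log(t+1).$$

\paragraph{Complexity.} A round consists of $O(q\log n)$ applications of Lemma~\ref{lem:steer} and of arithmetic on integers of $\poly(n)$ bits. All the fields involved have size $\poly(n)$ and can be found by exhaustive search.

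\medskip
This proves Theorem~\ref{thm:main}, given Theorem~\ref{thm:disperser}.

\section{Rank dispersers over small fields}\label{sec:dispersers}

In this section we prove Theorem~\ref{thm:disperser}. Let $\F=\F_r$. We first build a short list of matrices that preserve rank approximately. We then compose $O(\log n)$ layers of them to preserve it exactly, much as approximate halvers are composed in the sorting network of Ajtai, Koml\'os and Szemer\'edi \cite{AKS83}.

\subsection{Preserving most of the rank}

We start from the dimension expanders given by the monotone expanders of Bourgain and Yehudayoff, through the reduction of Dvir and Shpilka.

\begin{theorem}[\cite{BY13,DS11}]\label{thm:BY}
There are constants $d$ and $\alpha>0$ such that for every large enough $m$ one can construct in polynomial time $m\times m$ zero-one matrices $M_1,\ldots,M_d$ with the following property. Over every field, every subspace $U$ of dimension at most $m/2$ satisfies $\dim(U+\sum_iM_iU)\geq(1+\alpha)\dim U$.
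\end{theorem}

Let $\mathcal M$ consist of these matrices and their transposes, and let $\beta=\min(1,\alpha/d)$. The quantity $\dim(U+MU)-\dim U$ is the rank of the bilinear form $w^TMu$ on $U\times U^\perp$, so it does not change when $(U,M)$ is replaced by $(U^\perp,M^T)$. Hence for \emph{every} subspace $U\subseteq\F^m$ there is $M\in\mathcal M$ with
\begin{equation}\label{eq:expand}
\dim(U+MU)-\dim U\geq\beta\min(\dim U,\,m-\dim U).
\end{equation}
The next lemma is a version of the somewhere condenser of Li and Zhong \cite{LZ24}.

\begin{lemma}\label{lem:halve}
Let $V\subseteq\F^m\times\F^m$ have dimension $2\rho m$. One of the maps that send $(x,y)$ to $x$, to $y$, to $x+y$, or to $x+My$ with $M\in\mathcal M$, has rank at least $\big(\rho+\frac\beta5\min(\rho,1-\rho)\big)m$ on $V$.
\end{lemma}

\begin{proof}
Let the largest rank be $(\rho+g)m$. The first two maps show that $g\geq0$, and that the dimensions of $X=\{x:(x,0)\in V\}$ and $Y=\{y:(0,y)\in V\}$ lie between $(\rho-g)m$ and $(\rho+g)m$. The spaces $X+Y$ and $X+MY$ are contained in the images of $V$ under the other maps, and both contain $X$. Hence for every $M\in\mathcal M$,
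$$\dim(Y+MY)\leq2(\rho+g)m-\dim X\leq\dim Y+4gm.$$
By \eqref{eq:expand}, $4g\geq\beta(\min(\rho,1-\rho)-g)$, and the claim follows.
\end{proof}

To pass from one good map to maps that are good on average we take random linear combinations over an extension field. The analysis counts zeros with multiplicities, as for the mergers of \cite{DKSS13}.

\begin{lemma}\label{lem:merge}
Let $K$ be the extension of $\F$ of degree $\ell$, and let $B,C:\F^k\to K^m$ be $\F$-linear maps, where $B$ is injective. For a uniform $\lambda\in K$, the expected rank of $C+\lambda B$ over $\F$ is at least $(1-1/\ell)k$.
\end{lemma}

\begin{proof}
Represent an $\F$-linear map $\F^k\to K^m$ by an $m\times k$ matrix $M$ over $K$. Let $\widehat M$ consist of $\ell$ blocks of rows, where block $a\in\{0,\ldots,\ell-1\}$ is $M$ with its entries raised to the power $r^a$. The rank of $\widehat M$ over $K$ equals the rank of the map over $\F$, because the conjugates of an element of $K$ are obtained from its coordinates over $\F$ by an invertible matrix.

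Choose $k$ independent rows of $\widehat B$, coming from blocks $a_1,\ldots,a_k$. Fix $0\leq c<\ell$ and substitute $\lambda=\mu^{r^c}$, which permutes $K$. The corresponding rows of $\widehat{C+\lambda B}$ are $\widehat C_i+\mu^{e_i}\widehat B_i$, where $e_i=r^{(a_i+c)\bmod\ell}$. Their determinant is a polynomial in $\mu$ of degree exactly $\sum_ie_i$, since the rows $\widehat B_i$ are independent. At each $\mu\in K$ it vanishes to order at least $\dim\ker(C+\lambda B)$. Hence $\sum_\lambda\dim\ker(C+\lambda B)\leq\sum_ie_i$. The average of the right hand side over $c$ is at most $k|K|/\ell$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\eta=1/100$. There are absolute constants $c$ and $n_0=2^{i_0}\geq2$ with the following property. Whenever $n,m$ are multiples of $n_0$ and $n/3\leq m\leq n$, one can construct in time $\poly(n,r)$ a list of $r^c$ invertible $n\times n$ matrices such that, for every subspace $V\subseteq\F^n$, the first $m$ rows of a random matrix from the list have expected rank at least $(1-\eta)\min(\dim V,m)$ on $V$.
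\end{lemma}

\begin{proof}
Let $\delta=\eta/3$, choose a constant $s$ with $(1+\beta\delta/5)^s\geq6/\delta$, and put $u=n/2^s$. Note that $u\leq\delta m$. Lemma~\ref{lem:halve} never decreases the ratio between dimension and length. It multiplies this ratio by at least $1+\beta\delta/5$ while the ratio is at most $1-\delta$. Applying it $s$ times gives a constant number of maps $\F^n\to\F^u$ such that on every subspace $W$ one of them has rank at least
$$\min\left(\frac{6\dim W}{\delta2^s},\,(1-\delta)u\right).$$

Let $k=\dim V$ and $h=\lfloor m/u\rfloor$, so that $h\geq2^s/6$ and $hu\geq(1-\delta)m$. Choose $h$ of these maps in turn, each time taking for $W$ the common kernel in $V$ of the maps chosen so far. Either the final kernel has dimension at most $\delta k$, or every choice reduced the dimension by at least $\min(6k/2^s,(1-\delta)u)$. In both cases the $h$ maps together have rank at least $(1-2\delta)\min(k,m)$ on $V$. Listing all $h$-tuples and padding with zeros, we get maps $B_1,\ldots,B_J:\F^n\to\F^m$, one of which has at least this rank on $V$. By repeating maps we may take $J$ to be an absolute constant.

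Let $\ell=512\geq1/\delta$. We take $n_0$ to be a large enough multiple of $\ell2^s$, and identify $\F^m$ with $K^{m/\ell}$. Consider the $r^{\ell J}$ maps $\sum_i\lambda_iB_i$ with $\lambda_i\in K$. Fix all coefficients except that of the good map, and apply Lemma~\ref{lem:merge} on a maximal subspace of $V$ on which the good map is injective. It follows that the expected rank is at least $(1-3\delta)\min(k,m)$. Finally, in each matrix we replace dependent rows by independent ones, which only enlarges the row space, and add $n-m$ rows to make it invertible.
\end{proof}

\subsection{Preserving all of the rank}

Assume first that $V$ has dimension $N=2^h\geq n_0^2$ and lies in $\F^{2N}$. Index the coordinates by the integers in $(-N,N]$. A \emph{pivot} of $V$ is the position of the first nonzero coordinate of some nonzero vector of $V$. There are exactly $N$ pivots, and the number of pivots in an initial segment is the rank of the projection of $V$ on that segment. We will apply invertible maps to $V$ until the pivots are exactly $(-N,0]$. Composing these maps with the projection on $(-N,0]$ then gives a matrix that is injective on the original $V$.

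For an interval $I$, let $V_I$ be the projection on $I$ of the vectors of $V$ that vanish before $I$. The pivots of $V$ in $I$ are the pivots of $V_I$. Applying an invertible matrix to the coordinates in $I$ applies it to $V_I$ and leaves the pivots outside $I$ unchanged.

Let $a_j$ be the number of pivots larger than $2^j$, let $b_j$ be the number of non-pivots that are at most $-2^j$, and let $e_j=a_j+b_j$. The sequence $e_j$ is non-increasing, and $e_j=0$ for $j\geq h$. We use two operations.

\paragraph{The outer operation at scale $j$.} Suppose that $j<h$ and $e_{j-1}\leq2^{j-1}$. Apply a matrix from Lemma~\ref{lem:approx}, with $m=2^{j-1}$, to the interval $(2^{j-1},2^{j+1}]$. This interval has at most $a_{j-1}\leq m$ pivots, so the new $a_j$ is at most $a_{j+1}+\eta a_{j-1}$ in expectation.

On $I=(-2^{j+1},-2^{j-1}]$ we act dually. The non-pivots of $V_I$ are the positions of the last nonzero coordinates of the vectors of $V_I^\perp$, and applying $(\Gamma^{-1})^T$ to $V_I$ applies $\Gamma$ to $V_I^\perp$. We take for $\Gamma$ the same matrix as before, with the order of the coordinates reversed, and obtain the same bound for $b_j$. Thus
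\begin{equation}\label{eq:outer}
\E[\text{new }e_j]\leq e_{j+1}+\eta e_{j-1},
\end{equation}
and no other $e_{j'}$ changes.

\paragraph{The central operation at scale $i$.} Suppose that $e_i\leq2^i/4$. The interval $(-2^i,2^i]$ has $2^i+b_i-a_i$ pivots, a number between $\frac342^i$ and $\frac542^i$. Apply to it the best matrix from Lemma~\ref{lem:approx} with $m=3\cdot2^{i-1}$. This leaves at most $\frac54\eta2^i$ pivots in $(2^{i-1},2^i]$. The interval $(-2^i,2^{i-1}]$ now has at least $2^{i-1}$ pivots. Apply to it the best matrix with $m=2^{i-1}$, which leaves at most $\eta2^{i-1}$ non-pivots in $(-2^i,-2^{i-1}]$. As a result
\begin{equation}\label{eq:central}
e_{i-1}\leq e_i+2\eta2^i,
\end{equation}
and $e_j$ is unchanged for $j\geq i$.

\paragraph{The schedule.} Let $\Psi_i=\sum_{j\geq i}8^{j-i}e_j$. We run phases $i=h,h-1,\ldots,i_0+1$, maintaining that $\Psi_i\leq2^i/4$ when phase $i$ begins. This holds initially, as $\Psi_h=0$. A \emph{pass} consists of three layers:
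\begin{enumerate}
\item the central operation at scale $i$;
\item the outer operations at all scales $i\leq j<h$ with $j-i$ even;
\item the outer operations at all scales $i\leq j<h$ with $j-i$ odd.
\end{enumerate}
After the first layer $e_{i-1}\leq2^{i-1}$, and the other layers do not change $e_{i-1}$. So the hypothesis of every outer operation holds.

The operations in an outer layer act on disjoint intervals, and we give them all \emph{the same} position in their lists of matrices. We choose this position so as to minimize $\Psi_i$. Write $\Psi_i=\Psi^{\rm even}+\Psi^{\rm odd}$ according to the parity of $j-i$, and let $\Psi$ be the value of $\Psi_i$ before the pass. By \eqref{eq:outer}, \eqref{eq:central} and linearity of expectation, after the second layer
$$\Psi^{\rm even}\leq(\tfrac18+8\eta)\Psi+\eta e_{i-1}\leq\Psi/4+2\eta^22^i.$$
Likewise, after the third layer $\Psi^{\rm odd}\leq(\frac18+8\eta)\Psi^{\rm even}\leq\Psi^{\rm even}$. So the pass ends with $\Psi_i\leq\Psi/2+4\eta^22^i$, which is again at most $2^i/4$.

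A phase consists of six passes followed by one more central operation. After the passes $\Psi_i\leq(\frac1{256}+8\eta^2)2^i\leq2^i/200$, and so the phase ends with
$$\Psi_{i-1}=e_{i-1}+8\Psi_i\leq9\Psi_i+2\eta2^i\leq2^{i-1}/4.$$

After the last phase $\Psi_{i_0}\leq2^{i_0}/4<8^{i_0}$, which forces $e_{2i_0}=0$. All misplaced pivots and non-pivots now lie in $(-n_0^2,n_0^2]$. One invertible matrix on this interval, found by Gaussian elimination, moves its pivots to its first half.

\begin{proof}[Proof of Theorem~\ref{thm:disperser}]
In the case just treated, the index $s$ lists the $O(h)$ chosen positions and the entries of the last matrix. It has $O(h\log r)$ bits, it determines the composed map, and it is found in time $\poly(N,r)$.

In general, let $N$ be the least power of two that is at least $\max(n,n_0^2)$. Replace $V$ by $V\times\F^{N-k}\times\{0\}\subseteq\F^n\times\F^{N-k}\times\F^{N+k-n}$, and let $A'_s$ be the $N\times2N$ matrix with index $s$. Let $A_s$ be the restriction of $A'_s$ to $\F^n$, followed by the quotient map by $A'_s(\F^{N-k})$, in a basis computed from $A'_s$. (If the quotient does not have dimension $k$, put $A_s=0$.) If $A'_s$ is injective on the padded space, then $A_s$ is injective on $V$.
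\end{proof}

\section{Memory with defects}\label{sec:defects}

In a defective memory some cells are stuck, each at $0$ or at $1$, and only the writer knows which. This generalizes the last round of a WOM code, but the method of \cite{CKVY20} relies on all stuck cells having the same value. Shpilka \cite{Shp13} gave a randomized scheme that approaches capacity using $O(\log^3n)$ additional cells that are known to be clean. Without clean cells, capacity is approached by the randomized encoder of \cite{GS12}, and within $\epsilon$ by a deterministic encoder that runs in time $n^{O(1/\epsilon)}$ \cite{CGY24}. In the model of \cite{Shp13} we obtain the following.

\begin{theorem}
Given $O(\log n)$ clean cells, one can store $k$ bits in any $n$ cells of which at least $k$ are not stuck. Encoding and decoding take deterministic polynomial time.
\end{theorem}

\begin{proof}
Let $S$ be a set of $k$ working cells. Use Theorem~\ref{thm:disperser} to find a binary matrix $A_s$ whose columns in $S$ are independent, and write $s$ on the clean cells. Set the cells of $S$ so that the content $y$ of the $n$ cells satisfies $A_sy=x$, where $x$ is the message.
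\end{proof}

\begin{remark}
The union of the row spaces of the binary matrices $A_s$ shows all $2^k$ patterns on every set of $k$ coordinates. Combined with the hashing of $[n]$ into $[k^2]$ from \cite{NSS95}, this gives explicit $(n,k)$-universal sets of size $2^kk^{O(1)}\log n$. The size obtained in \cite{NSS95} is $2^kk^{O(\log k)}\log n$.
\end{remark}

\section{Reaching the optimal length}\label{sec:optimal}

In this section we prove Theorem~\ref{thm:optimal}. Constants may depend on $t$.

\paragraph{The lower bound.} We use the counting argument of \cite{RS82}. Take a code of length $N$, and in each round choose the message that leaves the fewest free cells. Let $k_i$ be their number after round $i$, with $k_0=N$. Different messages lead to different words. So with $q=t+2-i$,
$$|\Omega_i|\leq\sum_{j\geq k_i}\binom{k_{i-1}}j=q^{k_{i-1}}\sum_{j\geq k_i}(q-1)^{-j}\Pr[\mathrm{Bin}(k_{i-1},1-1/q)=j]\leq\frac{q^{k_{i-1}}}{(q-1)^{k_i}}.$$
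For $i=1$ every probability in the sum is $O(N^{-1/2})$ and $q-1\geq2$, so we gain a factor $O(N^{-1/2})$. The product over $i$ telescopes to $\prod_i|\Omega_i|=O((t+1)^N/\sqrt N)$. This proves the first part of the theorem.

\paragraph{The basic idea.} Section~\ref{sec:construction} needs $\Theta(\log n)$ pieces because a piece of size $N$ leaves $\Theta(N)$ bits to its successors. We now impose additional linear equations on $v$, taken from a polar code \cite{Ari09}, which let the reader infer most of the values of $v$ from its support. Each equation costs one symbol of the message and saves one symbol of the values. Only $N^{1-\gamma}$ bits are left over, so the logarithms of the sizes of the pieces decrease geometrically.

Ar\i kan's transform is an invertible linear map on $\F_r^{2^d}$. When it is applied to independent symbols with rational probabilities, the distribution of each output symbol given the earlier ones can be computed exactly in polynomial time \cite{Ari09}. We need the strong polarization theorem of B\l asiok et al.\footnote{It is stated there for symmetric channels. The form below follows by splitting the values of $W$ so that it becomes uniform, and taking the channel $a\mapsto(a+V,W)$.}

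\begin{theorem}[\cite{BGNRS22}]\label{thm:polar}
Let $r$ be a prime, and let $(V,W)$ be a pair of finite random variables with rational probabilities, where $V\in\F_r$. Take $2^d$ independent copies $(V_i,W_i)$, and let $U$ be the Ar\i kan transform of $(V_i)_i$. For every $\delta>0$ there is $\rho<1$ such that the fraction of indices $i$ with $\delta^d<H(U_i\mid U_{<i},W_1,\ldots,W_{2^d})/\log r<1-\delta^d$ is $O(\rho^d)$.
\end{theorem}

\begin{lemma}\label{lem:table}
There is $\gamma>0$ with the following property. Let $2\leq q\leq t+1$, let $N$ be a large multiple of $t+1$, and put $k=qN/(t+1)$ and $k'=(1-1/q)k$. One can sample in polynomial time a table and a number $s$ such that, with probability at least $1-2^{-N}$, we have $-1\leq s\leq N^{1-\gamma}$ and the following holds. For every $T\subseteq[N]$ of size $k$ and every message of $\lfloor kH(1/q)+s\rfloor$ bits, one can compute a set $T'\subseteq T$ of size $k'$ and a string of $s+O(\log N)$ bits from which the message can be recovered. Given the table, both directions take deterministic polynomial time.
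\end{lemma}

\begin{proof}
Consider the following experiment. Put each element of $[N]$ in $T$ independently with probability $k/N$, choose $V\in G_q^N$ uniformly among the vectors supported on $T$, and let $W=\supp(V)$. Given $W$, the vector $V$ is uniform among those with support $W$ and is independent of $T$. In particular $H(V\mid W)=k'\log(q-1)$.

Cut $[N]$ into blocks of length $2^d\in(\sqrt N/2,\sqrt N]$ and a shorter remainder. In each component of $V$ apply Ar\i kan's transform to every block, leaving the remainder as it is. List the resulting symbols as $U_1,\ldots,U_{\omega N}$, component after component, and let $r(i)$ be the size of the field of $U_i$. Put $h_i=H(U_i\mid U_{<i},W)/\log r(i)$. By sampling we estimate all the $h_i$ to within $N^{-21}$, except with probability $2^{-2N}$. Let $F$ be the set of indices whose estimate is at least $1-2N^{-21}$, and put
$$\Lambda=\sum_{i\in F}\log r(i),\qquad s=k'\log(q-1)-\Lambda.$$
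Every $i\in F$ has $h_i\geq1-N^{-20}$. Apply Theorem~\ref{thm:polar} with $\delta=2^{-50}$ to each component, with the support and the earlier components as side information. It shows that all but $N^{1-\Omega(1)}$ of the indices outside $F$ have $h_i\leq N^{-21}$. The chain rule now gives $-1\leq s\leq N^{1-\gamma}$.

Call $T$ \emph{good} if the map $V\mapsto U_F$, on the vectors supported on $T$, is onto. Given a set $T$ that is not good, $U_F$ lies in a proper subgroup and has entropy at most $\Lambda-1$. On the other hand $H(U_F\mid T)\geq H(U_F\mid W)\geq\Lambda-O(N^{-19})$. So $T$ is good with probability $1-O(N^{-19})$.

Call $V$ \emph{good} if, for every $i\in F$, the distribution of $U_i$ given the actual values of $U_{<i}$ and $W$ is $N^{-2}$-close to uniform. By the inequalities of Pinsker and Markov, this has probability $1-O(N^{-7})$. For a good $V$ of weight $k'$, the product of $\Pr[U_i\mid U_{<i},W]$ over all $i$ is $(q-1)^{-k'}$, and the product over $i\in F$ is at most $2^{1-\Lambda}$. The product over $i\notin F$ is therefore at least $2^{-s-1}$. Arithmetic coding of the symbols outside $F$ thus describes $V$ in at most $s+3$ bits to a reader who knows $W$ and $U_F$.

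The event that $|T|=k$ and $\wt(V)=k'$ has probability at least $(N+1)^{-2}$, as these are the most likely counts. Hence, for a uniform $T$ of size $k$, with probability $\Omega(N^{-2})$ both $T$ and $V$ are good and $\wt(V)=k'$. In particular some set of size $k$ is good, so the number $f_j$ of indices of $F$ in component $j$ is at most $k$.

We view a message as an element $m\in\prod_j\F_{r_j}^{k-f_j}$. By \eqref{eq:H} this set has size $q^k2^{-\Lambda}=2^{kH(1/q)+s}$. The table contains $F$ and $N^4$ independent entries. An entry consists of a permutation $\pi$ of $[N]$, a $(k-f_j)\times N$ matrix $A_j$ over $\F_{r_j}$ for each $j$, and vectors $c$ and $g$, all uniformly random. Given $T$ and $m$, the encoder considers the linear system
$$\supp(v)\subseteq\pi(T),\qquad U_F(v)=c,\qquad A_jv^{(j)}=m^{(j)}+g^{(j)}\quad(1\leq j\leq\omega).$$
The entry \emph{succeeds} if the system has a unique solution, this solution has weight $k'$, and its description has at most $s+3$ bits.

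If $\pi(T)$ is good, then the system is nonsingular with probability at least $4^{-\omega}$ over the matrices. In that case its solution is uniform over the choice of $c$ and $g$. So an entry succeeds with probability $\Omega(N^{-2})$, and all entries fail with probability $\exp(-\Omega(N^2))$. We take a union bound over the at most $(2q)^N$ pairs $(T,m)$.

The encoder uses the first successful entry. It outputs $T'=\pi^{-1}(\supp(v))$, the number of the entry and the description of $v$. The decoder recovers $v$ and then $m$.
\end{proof}

\paragraph{The encoding scheme.} Let $N_1$ be a multiple of $t+1$, and let $N_{j+1}$ be $N_j^{1-\gamma/2}$ rounded up to such a multiple. Let $N_J$ be the last term that is at least $2\log n$. We use regions of $N_1,\ldots,N_J$ cells, where $N_1$ is minimal subject to $\sum_{j\leq J}N_j\geq n$. Increasing $N_1$ by $t+1$ increases each term by at most $t+1$, and $J=O(\log\log n)$, so the sum is $n+O(\log n)$.

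Round $i$ uses $q=t+2-i$, and begins with exactly a fraction $q/(t+1)$ of every region free. Put the message, of $\lceil R_in\rceil$ bits, in a buffer. For $j=1,\ldots,J$, remove $\lfloor R_iN_j+s_j\rfloor$ bits from the buffer, padding with zeros if necessary, and write them on region $j$ using Lemma~\ref{lem:table}. Append the resulting string to the buffer, padded to a fixed length $s_j+O(\log N_j)$. Finally, write the buffer on the header of the round. The decoder reverses these steps.

\paragraph{Analysis.} If $\ell_j$ is the length of the buffer after region $j$, then
$$\ell_j\leq\max(\ell_{j-1}-R_iN_j,\,s_j)+O(\log N_j).$$
For large $n$ we have $s_j\leq R_iN_{j+1}$. By induction,
$$\ell_j\leq R_i(N_{j+1}+\cdots+N_{J+1})+O(\log N_1+\cdots+\log N_j).$$
Since $N_{J+1}<2\log n$ and the numbers $\log N_j$ decrease geometrically, $\ell_J=O(\log n)$. The probability that one of the tables is bad is at most $tJ/n^2\leq1/n$. This completes the proof of Theorem~\ref{thm:optimal}.

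\section{The whole capacity region}\label{sec:region}

We now prove Theorem~\ref{thm:region}. As in \cite{BS13} we use polarization \cite{Ari09}, which we measure by the potential used by Guruswami and Xia \cite{GX15}. The difference is that our encoder makes every choice deterministically, after seeing the memory and the message, and records its choices in a short header.

For a bit $Y$ with $\Pr[Y=1]=\pi$ let $Z(Y)=2\sqrt{\pi(1-\pi)}$, and recall that $H(Y)\leq Z(Y)$. Let $\psi(z)=\sqrt{z(1-z)}$. This function is concave and satisfies $|\psi(z)-\psi(z')|\leq\sqrt{|z-z'|}$. Suppose that $Y,Y'$ are independent, with $Z(Y)=a$ and $Z(Y')=b$. A direct calculation shows that $Z(Y\oplus Y')=\phi(a,b):=\sqrt{a^2+b^2-a^2b^2}$, and that the expectation of $Z(Y'\mid Y\oplus Y'=u)$ over $u$ is $ab$.

\begin{lemma}\label{lem:pair}
There is $\rho<1$ such that the following holds for every large power of two $M$. Let $(a_i)$, for $i\in\B^{\log M}$, be numbers in $[0,1]$ with average $z$. Let $z^-_\tau$ and $z^+_\tau$ be the averages over $i$ of $\phi(a_i,a_{i\oplus\tau})$ and of $a_ia_{i\oplus\tau}$, respectively. Then some $\tau\neq0$ satisfies $\psi(z^-_\tau)+\psi(z^+_\tau)\leq2\rho\,\psi(z)$.
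\end{lemma}

\begin{proof}
Let $z^\pm$ be the average of $z^\pm_\tau$ over all $\tau$, including $0$. For uniform $i$ and $\tau$ the indices $i$ and $i\oplus\tau$ are independent, so $z^+=z^2$. The function $\phi$ is convex in each argument and is at most $a+b-ab$, so $z\sqrt{2-z^2}\leq z^-\leq z(2-z)$. Writing $1-z^-=(1-(z^-)^2)/(1+z^-)$, we get
$$\psi(z^-)+\psi(z^+)\leq\Big(\sqrt{(2-z)(1-z^2)}+\sqrt{z(1+z)}\Big)\psi(z).$$
The two radicands sum to $2-z^2(1-z)$, and they are different at $z=0$ and at $z=1$. So the bracket is less than $2$ on all of $[0,1]$, and by compactness it is at most $2\rho_0$ for some $\rho_0<1$. By concavity, the average of $\psi(z^-_\tau)+\psi(z^+_\tau)$ over all $\tau$ is at most $2\rho_0\psi(z)$. Omitting $\tau=0$ increases the average by a factor of at most $M/(M-1)$.
\end{proof}

\begin{lemma}\label{lem:shape}
There is $\gamma>0$ with the following property. Let $Y_1,\ldots,Y_N$ be independent bits whose probabilities are rationals of $O(\log N)$ bits. Given these probabilities and a string $x\in\B^N$, one can compute in deterministic polynomial time a word $y$ with $\Pr[Y=y]>0$ and $\wt(y)\leq\E\,\wt(Y)+O(N^{1-\gamma})$, and a header of $O(N^{1-\gamma})$ bits. The first $\sum_iH(Y_i)-O(N^{1-\gamma})$ bits of $x$ can be computed in polynomial time from $y$ and the header alone.
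\end{lemma}

\begin{proof}
By adding constant bits we may assume that $N$ is a large power of two. Let $d=\lfloor(\log N)/10\rfloor$ and $\delta=N^{-0.4}$. A \emph{test} on $M$ bits is a function $f(y)=\frac1M\sum_if_i(y_i)$, where $f_i:\B\to[0,1]$.

We describe a recursion of depth $d$. A call at depth $j$ receives a product distribution $Y$ on $M=N/2^j$ bits, and at most $2j+1$ tests. It returns a word $y$ of positive probability such that $|f(y)-\E f(Y)|\leq2^{d-j}\delta$ for each of its tests. We denote by $h$ and $z$ the averages of $H(Y_i)$ and of $Z(Y_i)$ in the call. The root receives the single test $\wt(y)/N$.

\emph{Inner calls.} Choose $\tau$ by Lemma~\ref{lem:pair}, with $a_i=Z(Y_i)$, and record it in the header. For each pair $\{i,i\oplus\tau\}$ form the sum of its two bits and the second of its two bits. Let $U$ be the vector of sums and $V$ the vector of second bits.

First recurse on the distribution of $U$. Its tests are $u\mapsto\E[f(Y)\mid U=u]$ for every given test $f$, together with the averages over $i$ of $H(V_i\mid U_i=u_i)$ and of $Z(V_i\mid U_i=u_i)$. Let $u$ be the result. Then recurse on the distribution of $V$ given $U=u$, which is again a product distribution, with the given tests viewed as functions of $V$. The two results determine $y$. The errors of the two calls add up, as required.

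\emph{Leaves.} Let $\xi_1,\ldots,\xi_M$ be pairwise independent and uniform in $\{0,\frac1N,\ldots,\frac{N-1}N\}$, generated from a seed of $2\log N$ bits. If $z<1/2$, let $\xi'=\xi$. If $z\geq1/2$, take the next $M$ bits $x_1,\ldots,x_M$ of $x$ and let $\xi'_i=\xi_i+x_i/2\bmod1$. In both cases set $y_i=1$ exactly when $\xi'_i<\pi_i$, where $\pi_i=\Pr[Y_i=1]$. This word always has positive probability. Over a random seed, each test has variance at most $1/M\leq N^{-0.9}$ and mean within $1/N$ of $\E f(Y)$. So with probability $1-o(1)$ all the tests are accurate to within $\delta$.

In a leaf with $z\geq1/2$, call $i$ an \emph{exception} if $y_i$ differs from the indicator of $\xi'_i<1/2$. The expected number of exceptions is at most
$$1+\sum_i|\pi_i-\tfrac12|\leq1+M\sqrt{1-z}\leq1+2M\psi(z).$$
We search for a seed for which all tests are accurate and, if $z\geq1/2$, the number of exceptions is at most twice this bound. The header records the type of the leaf, the seed and the exceptions.

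\emph{Decoding.} From the final word and the shifts $\tau$, the decoder computes the word returned by every leaf. In a leaf with $z\geq1/2$, this word, the exceptions and the seed determine the $M$ bits of $x$.

\emph{Analysis.} Every test is accurate to within $e=2^d\delta\leq N^{-0.3}$, which gives the bound on $\wt(y)$. Thanks to the two added tests and the chain rule, the two children of a call satisfy
$$h'+h''\geq2h-e,\qquad\psi(z')+\psi(z'')\leq2\rho\,\psi(z)+\sqrt e.$$
Hence the average of $h$ over the leaves is at least $\frac1N\sum_iH(Y_i)-de$, and the average of $\psi(z)$ over the leaves is at most $\kappa=\rho^d+d\sqrt e=N^{-\Omega(1)}$. A leaf with $z\geq1/2$ stores $M\geq Mh$ bits, and a leaf with $z<1/2$ has $h\leq z\leq\psi(z)$. So at least $\sum_iH(Y_i)-N(de+\kappa)$ bits are stored. The header has $O((2^d+\kappa N)\log N)$ bits.

The probabilities that arise are ratios of integers of $O(2^d\log N)$ bits, and we compute them exactly. The functions $H$, $Z$ and $\psi$ are evaluated to within $N^{-2}$, which affects only the constants in these bounds.
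\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:region}]
We use $n$ main cells and a header area for each round. In round $i$ we apply Lemma~\ref{lem:shape}, giving probability $1$ to the cells that are already written. The free cells get probability $p_i$, rounded down to a multiple of $1/n$. The resulting word is a legal write. By induction, round $i$ starts with at least $n\prod_{j<i}(1-p_j)-O(in^{1-\gamma})$ free cells, and so it stores $R_in-O(in^{1-\gamma})$ bits. The remaining bits of the message go to the header. All the headers together take $O(t^2n^{1-\gamma})$ cells.
\end{proof}

\subsection{Discussion}

Two gaps remain. At the point of maximal rate our explicit codes use $O(\log^2n)$ extra cells, and we reach the optimal $O(\log n)$ only with a random table. To remove the table one would need, among other things, an explicit set of polynomially many shifts that brings the weight of the solution of a linear system much closer to its mean than $\sqrt n$. The moment argument of Lemma~\ref{lem:steer} does not give this.

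The second gap concerns the points of the capacity region at which some $1/p_i$, with $i\geq2$, is not an integer. There our length is polynomial in $1/\epsilon$, and we do not know whether it can be made nearly linear. Finally, the constants in our constructions, including the exponents of the running times, are large, and the codes are not meant to be practical as they stand.

\begin{thebibliography}{BGNRS22}

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures and Algorithms}, 3, 1992.

\bibitem[AKS83]{AKS83} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi. Sorting in $c\log n$ parallel steps. \emph{Combinatorica}, 3, 1983.

\bibitem[Ar\i09]{Ari09} E.~Ar\i kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans. Inform. Theory}, 55, 2009.

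\bibitem[BGNRS22]{BGNRS22} J.~B\l asiok, V.~Guruswami, P.~Nakkiran, A.~Rudra and M.~Sudan. General strong polarization. \emph{J. ACM}, 69, 2022.

\bibitem[BS13]{BS13} D.~Burshtein and A.~Strugatski. Polar write once memory codes. \emph{IEEE Trans. Inform. Theory}, 59, 2013.

\bibitem[BY13]{BY13} J.~Bourgain and A.~Yehudayoff. Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders. \emph{Geom. Funct. Anal.}, 23, 2013.

\bibitem[CGM86]{CGM86} G.~D. Cohen, P.~Godlewski and F.~Merkx. Linear binary code for write-once memories. \emph{IEEE Trans. Inform. Theory}, 32, 1986.

\bibitem[CGY24]{CGY24} R.~Con, R.~Gabrys and E.~Yaakobi. One code fits all: strong stuck-at codes for versatile memory encoding. arXiv:2403.19061, 2024.

\bibitem[CKVY20]{CKVY20} Y.~M. Chee, H.~M. Kiah, A.~Vardy and E.~Yaakobi. Explicit and efficient WOM codes of finite length. \emph{IEEE Trans. Inform. Theory}, 66, 2020.

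\bibitem[DKSS13]{DKSS13} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.}, 42, 2013.

\bibitem[DS11]{DS11} Z.~Dvir and A.~Shpilka. Towards dimension expanders over finite fields. \emph{Combinatorica}, 31, 2011.

\bibitem[FV99]{FV99} F.-W. Fu and A.~J. Han Vinck. On the capacity of generalized write-once memory with state transitions described by an arbitrary directed acyclic graph. \emph{IEEE Trans. Inform. Theory}, 45, 1999.

\bibitem[Gal68]{Gal68} R.~G. Gallager. \emph{Information Theory and Reliable Communication}. Wiley, 1968.

\bibitem[GR08]{GR08} A.~Gabizon and R.~Raz. Deterministic extractors for affine sources over large fields. \emph{Combinatorica}, 28, 2008.

\bibitem[GRSZ26]{GRSZ26} Z.~Guo, R.~Raj, C.~Shangguan and Z.~Zhang. Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets. arXiv:2604.13431, 2026.

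\bibitem[GS12]{GS12} A.~Gabizon and R.~Shaltiel. Invertible zero-error dispersers and defective memory with stuck-at errors. In \emph{APPROX-RANDOM}, 2012.

\bibitem[GX15]{GX15} V.~Guruswami and P.~Xia. Polar codes: speed of polarization and polynomial gap to capacity. \emph{IEEE Trans. Inform. Theory}, 61, 2015.

\bibitem[Hee85]{Hee85} C.~Heegard. On the capacity of permanent memory. \emph{IEEE Trans. Inform. Theory}, 31, 1985.

\bibitem[HvC93]{HvC93} G.~E. Hinton and D.~van Camp. Keeping the neural networks simple by minimizing the description length of the weights. In \emph{COLT}, 1993.

\bibitem[LZ24]{LZ24} X.~Li and Y.~Zhong. Explicit directional affine extractors and improved hardness for linear branching programs. In \emph{CCC}, 2024.

\bibitem[NSS95]{NSS95} M.~Naor, L.~J. Schulman and A.~Srinivasan. Splitters and near-optimal derandomization. In \emph{FOCS}, 1995.

\bibitem[RS82]{RS82} R.~L. Rivest and A.~Shamir. How to reuse a ``write-once'' memory. \emph{Information and Control}, 55, 1982.

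\bibitem[Shp13]{Shp13} A.~Shpilka. New constructions of WOM codes using the Wozencraft ensemble. \emph{IEEE Trans. Inform. Theory}, 59, 2013. arXiv:1110.6590.

\bibitem[Shp14]{Shp14} A.~Shpilka. Capacity-achieving multiwrite WOM codes. \emph{IEEE Trans. Inform. Theory}, 60, 2014. arXiv:1209.1128.

\bibitem[TBB19]{TBB19} J.~Townsend, T.~Bird and D.~Barber. Practical lossless compression with latent variables using bits back coding. In \emph{ICLR}, 2019.

\end{thebibliography}

\end{document}
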